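\documentclass{article}
\usepackage[british]{babel}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[a4paper,body={16cm,23cm}]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Fp}{\mathbb{F}_{\!p}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Xn}{X_{\textnormal{nsp}}}

\begin{document}

\title{A height inequality for pairs of points on modular curves}
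\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider a modular curve of odd level attached to a group containing the scalars. We prove that two points of large height on it, representing non-isogenous elliptic curves, are almost orthogonal in all but a bounded number of Hecke eigenspaces of the Jacobian. The bound is absolute and the two heights may have any ratio. The proof rests on a description, up to an absolute constant, of the ample classes on a product of two such curves. We deduce effective height bounds for points of low degree. In Serre's problem on the Galois structure of the $p$-torsion, they reach degree $p^{1-\varepsilon}$ for a non-split Cartan subgroup and degree $p^{3/2-\varepsilon}$ for the exceptional subgroups, provided that distinct conjugates of the elliptic curve are not isogenous. For the normaliser of a non-split Cartan subgroup, one isogeny class and its conjugates may escape.
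\end{abstract}

\section{Introduction}

Let $N$ be an odd integer and let $\cH$ be a subgroup of $\GL_2(\ZZ/N\ZZ)$ containing the scalars. Write $X_{\cH}$ for the associated compact modular curve over $\QQ$ and $J_{\cH}$ for its Jacobian. When $N=p$ is prime, these curves govern Serre's problem~\cite{serre} of finding the possible images of Galois in $\PGL(E[p])$. Among them are $\Xn(p)$ and $\Xn^+(p)$, attached to a non-split Cartan subgroup and to its normaliser. Rebolledo and Wuthrich~\cite{rw} describe their points as elliptic curves with an oriented necklace and with a necklace, respectively.

To see what is needed to bound heights on these curves, suppose that $J_{\cH}$ has a non-zero quotient $A$ of rank zero. A rational point then has torsion image in $A$, and this bounds its height. For a point of degree $d$, we only learn that the images of its $d$ conjugates add up to a torsion point. One would like to know that they are too close to being orthogonal for this to happen. For $\Xn^+(p)$ no quotient of rank zero is expected, as Chen's isogeny~\cite{chen} shows that all the relevant functional equations have sign $-1$. Here many Hecke eigenspaces of the Mordell--Weil group are lines, and one would like to know that two points cannot be collinear in many eigenspaces.

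Our main result, Theorem~\ref{main_thm}, answers both questions. Let $X$ and $X'$ be geometric components of two such modular curves, of genera $g,g'\geq 2$. For any homomorphism $u$ between their Jacobians, defined over the field $k$ given below, the N\'eron--Tate pairing satisfies
\begin{equation*}
 \bigl|\langle ux,y\rangle\bigr|\leq \frac{10\,\|u\|}{\sqrt{gg'}}\;|x|\,|y|
\end{equation*}
as soon as $x\in X(\bar\QQ)$ and $y\in X'(\bar\QQ)$ are not isogenous and both heights exceed an effective constant. On $\Xn^+(p)$, for instance, this says that the squared cosines of the angles between $x$ and $y$ in the roughly $p^2/24$ eigenspaces add up to at most $200+o(1)$, whatever $p$ is.

Section~\ref{corr_sec} contains the geometry: up to a constant factor, the only obstructions to the ampleness of a class on $X\times X'$ are its self-intersection and the modular correspondences. Section~\ref{height_sec} turns this into the inequality above. In Section~\ref{degree_sec} we apply it to points of degree $d$ on an arbitrary $X_{\cH}$. If this curve is geometrically connected, any quotient of rank zero and dimension greater than $200\,d^2$ gives an effective height bound for the points whose conjugates are pairwise non-isogenous. Section~\ref{examples_sec} treats the non-split Cartan curves and the exceptional curves.

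Over $\QQ$, the work of Serre, Mazur, and Bilu, Parent and Rebolledo~\cite{bpr} reduces Serre's problem to $\Xn^+(p)$. \c{T}urca\c{s}~\cite{turcas} has deduced a uniform bound on $p$ in each degree from the Bombieri--Lang conjecture, of which proofs have been announced by OpenAI and by Alp\"oge with a collaborator. According to~\cite[\S1.4]{turcas}, the latter announcement, which omits the proofs, also includes Vojta's conjecture and a bound $p\ll d^4$. We use none of this. Our results hold in much larger degrees than $p^{1/4}$, but their conclusion is weaker and they fall short of a solution of Serre's problem. We do not estimate our height bounds in terms of $p$, and on $\Xn^+(p)$ we cannot remove the last isogeny class. Finiteness in these degrees, without a height bound, is already known by Frey's application~\cite{frey} of Faltings's theorem.

\subsection*{Notations}

Let $k$ be the compositum of the quadratic subfields of $\QQ(\zeta_N)$. As $\det\cH$ contains all squares, the geometric components of $X_{\cH}$ are defined over $k$. They have good reduction outside $N$; see~\cite{dr}. The letters $X$ and $X'$ always denote components of genus at least two of curves $X_{\cH}$ and $X_{\cH'}$ of level $N$, where both groups contain the scalars.
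\begin{center}
 \begin{tabular}{cl}
  Symbol & Meaning \\ \hline \\[-2ex]
  $J,\ J'$ and $g,\ g'$ & Jacobians and genera of $X$ and $X'$ \\
  $u^{\dagger}$ & Adjoint of $u\in\Hom(J,J')\otimes\RR$ for the principal polarisations \\
  $(u,v)$ and $\|u\|$ & Trace of $u^{\dagger}v$ on $H_1(X,\RR)$ and the associated Euclidean norm \\
  $\langle\cdot,\cdot\rangle$ and $|\cdot|$ & N\'eron--Tate pairing and norm, with $\tfrac12|\cdot|^2$ attached to the theta divisor
 \end{tabular}
\end{center}
A point $x\in X(\bar\QQ)$ also stands for the class of $x$ minus a cusp in $J(\bar\QQ)\otimes\RR$. By the Manin--Drinfeld theorem, this class does not depend on the cusp. Two non-cuspidal points are called isogenous if their elliptic curves are isogenous over $\bar\QQ$.

\section{Correspondences between modular curves}\label{corr_sec}

\subsection{Divisors on a product}

Let $F$ and $F'$ be the classes of the fibres $\{x\}\times X'$ and $X\times\{y\}$. The N\'eron--Severi group of $X\times X'$ over $\bar\QQ$ is $\ZZ F\oplus\ZZ F'\oplus\Hom(J,J')$. The class $P_u$ of a homomorphism $u$ is orthogonal to $F$ and $F'$, and $P_u\cdot P_v=-(u,v)$.

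By a \emph{correspondence} we mean an effective divisor $C$ on $X\times X'$ containing no fibre. Its \emph{degrees} are $a=C\cdot F$ and $b=C\cdot F'$. It sends a point $x\in X$ to an effective divisor $C(x)$ of degree $a$ on $X'$. If $u_C$ is the induced homomorphism, then the class of $C$ is $bF+aF'+P_{u_C}$.

\begin{lem}\label{adj_lem}
A reduced correspondence $C$ of degrees $a$ and $b$ satisfies
\begin{equation*}
 \|u_C\|^2\leq 2ab+2\min\bigl\{a(g-1),\ b(g'-1)\bigr\}.
\end{equation*}
\end{lem}

\begin{proof}
Suppose first that $C$ is irreducible. Adjunction gives $2p_a(C)-2=C^2+a(2g-2)+b(2g'-2)$. By the Riemann--Hurwitz formula, the left hand side is at least $a(2g-2)$ and at least $b(2g'-2)$. Hence $C^2\geq -b(2g'-2)$ and $C^2\geq -a(2g-2)$. Both inequalities extend to reduced $C$, because distinct components meet non-negatively. Now use $C^2=2ab-\|u_C\|^2$.
\end{proof}

\subsection{Correspondences of small degree}

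Write $X(\CC)$ and $X'(\CC)$ as the compactified quotients of the upper half plane $\HH$ by congruence subgroups $\Gamma$ and $\Gamma'$.

\begin{defi}
A correspondence is \emph{modular} if each of its components is the closure of the image of a graph $\{(\tau,\gamma\tau)\}\subset\HH\times\HH$ with $\gamma\in\GL_2^+(\QQ)$.
\end{defi}

The two coordinates of a non-cuspidal point on a modular correspondence are isogenous. Hecke correspondences are modular, and so is the correspondence in~\cite{rw} which sends a necklace to its antipodal pairs of pearls.

Let $T_2$ be the correspondence on $X_{\cH}$ given by the three isogenies of degree two. Since $\cH$ contains the scalars, $T_2$ equals its transpose and $T_2\circ T_2$ preserves each geometric component. We write $T$ and $T'$ for the resulting correspondences of degree $9$ on $X$ and $X'$.

\begin{lem}\label{commute_lem}
Let $C$ be a correspondence defined over $k$ whose first degree satisfies $18\,a<\frac{21}{200}(g'-1)$. Then $T'\circ C=C\circ T$.
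\end{lem}

\begin{proof}
Reduce modulo a prime of $k$ above $2$; its residue field is contained in $\mathbb F_4$. By the Eichler--Shimura relation, $T_2$ reduces to the sum of the Frobenius and its transpose. So $T$ and $T'$ act on the reduced Jacobians as $\pi+4+4\pi^{-1}$, where $\pi$ is the Frobenius over $\mathbb F_4$. This commutes with the reduction of $u_C$. Reduction is injective on homomorphisms, so $T'u_C=u_CT$.

Fix $x_0\in X$. For every $x\in X$, the two effective divisors
\begin{equation*}
 T'C(x)+CT(x_0)\qquad\text{and}\qquad CT(x)+T'C(x_0)
\end{equation*}
of degree $18\,a$ are then linearly equivalent. Abramovich~\cite[Theorem~0.1]{abramovich} proved that the gonality of $X'$ over $\CC$ is at least $\frac{21}{200}(g'-1)$. Hence they are equal. For all but finitely many $x$, the supports of $T'C(x)$ and $CT(x)$ avoid those of $T'C(x_0)$ and $CT(x_0)$, and so $T'C(x)=CT(x)$.
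\end{proof}

\begin{prop}\label{small_prop}
A correspondence as in Lemma~\ref{commute_lem} is modular.
\end{prop}

\begin{proof}
For a closed analytic curve $Z\subset\HH\times\HH$, call $\tau\in\HH$ \emph{regular} if there is a disc $U$ around $\tau$ such that $Z\cap(U\times\HH)$ is a union of graphs of holomorphic maps $U\to\HH$. These graphs are then the irreducible components of $Z\cap(U\times\HH)$. Therefore $\tau$ is regular for a finite union of curves if and only if it is regular for each of them.

Let $Z$ be the preimage of $C$ and let $R$ be its set of irregular points. The image of $R$ in $X$ is finite. Indeed, away from finitely many points of $X$, the support of $C$ is an unramified covering whose second coordinate avoids the cusps and the elliptic points.

The preimage of $T$ is the union of the graphs of a set $\mathcal T\subset\PGL_2^+(\QQ)$, which is stable under inversion and consists of finitely many double cosets of $\Gamma$. Define $\mathcal T'$ in the same way. Lemma~\ref{commute_lem} gives an equality of finite unions
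\begin{equation*}
 \bigcup_{\gamma\in\mathcal T}(\gamma\times1)Z=\bigcup_{\gamma'\in\mathcal T'}(1\times\gamma')Z .
\end{equation*}
The irregular set is $\mathcal TR$ on the left and $R$ on the right. Thus the image of $R$ is a finite set of non-cuspidal points stable under $T$. The quotients of an elliptic curve by its subgroups of order a power of $4$ have infinitely many $j$-invariants, so $R$ is empty.

It follows that the normalisation of $Z$ is a covering space of $\HH$ through the first projection. Hence each component of $Z$ is the graph of a holomorphic map $\gamma\colon\HH\to\HH$. The displayed equality gives the same conclusion for the second projection, so $\gamma\in\PSL_2(\RR)$. The graphs of all elements of $\gamma\Gamma$ lie in $Z$, and they fall into at most $a$ classes modulo $\Gamma'$. So $\gamma$ belongs to the commensurator of $\PSL_2(\ZZ)$, which is $\PGL_2^+(\QQ)$.
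\end{proof}

\subsection{The ample cone}

The class $\alpha F+\beta F'+P_u$ has square $2\alpha\beta-\|u\|^2$, so it can only be nef if $\alpha\beta\geq\frac12\|u\|^2$. The next theorem is a converse, up to a constant and up to modular correspondences.

\begin{thm}\label{cone_thm}
Let $u\in\Hom_k(J,J')\otimes\RR$ and let $\alpha,\beta>0$ satisfy $\alpha\beta\geq 90\,\|u\|^2$. Then $\alpha F+\beta F'+P_u$ is the sum of an ample class and a non-negative combination of modular correspondences.
\end{thm}

\begin{proof}
We may assume that $\|u\|=1$. Put $\lambda=\sqrt{\alpha/\beta}$ and $D=\lambda F+\lambda^{-1}F'$, so that our class is $sD+P_u$ with $s\geq\sqrt{90}$. A correspondence $C$ of degrees $a$ and $b$ has $D\cdot C=\lambda a+\lambda^{-1}b\geq2\sqrt{ab}$. Set $\sigma=9.3$ and
\begin{equation*}
 \mathcal K=\bigl\{w\in\Hom(J,J')\otimes\RR\ \bigm\vert\ \sigma D+P_w\text{ is nef}\,\bigr\}.
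\end{equation*}
This closed convex set contains $0$. It is defined by the inequalities
\begin{equation}\label{wall_eq}
 (w,u_C)\leq\sigma\,D\cdot C,
\end{equation}
one for each irreducible correspondence $C$. Let $v$ be the point of $\mathcal K$ nearest to $u$. Then $\|v\|\leq1$. The absolute Galois group of $k$ acts by isometries which preserve $\mathcal K$ and fix $u$, so it fixes $v$.

Call an irreducible correspondence \emph{tight} if~\eqref{wall_eq} is an equality for $w=v$. Let $C$ be a non-empty sum of finitely many distinct tight correspondences, with degrees $a$ and $b$. Then $2\sigma\sqrt{ab}\leq(v,u_C)\leq\|u_C\|$, and Lemma~\ref{adj_lem} yields $(4\sigma^2-2)\,ab\leq2b(g'-1)$. Therefore
\begin{equation*}
 18\,a\leq\frac{18}{2\sigma^2-1}\,(g'-1)=\frac{18}{171.98}\,(g'-1)<\frac{21}{200}\,(g'-1).
\end{equation*}
In particular there are only finitely many tight correspondences. Their sum is defined over $k$, because $v$ is. By Proposition~\ref{small_prop}, they are all modular.

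Next, suppose that~\eqref{wall_eq} fails to be a strict inequality somewhere on the ball $\|w\|\leq2$. Then $\|u_C\|^2\geq\sigma^2ab$, so Lemma~\ref{adj_lem} bounds $a$, $b$ and $\|u_C\|$. This leaves finitely many classes of $C$, and hence $\mathcal K$ is a polyhedron near $v$. As $v$ is the nearest point to $u$, we can write $u-v=\sum n_C\,u_C$ with $n_C\geq0$, the sum running over tight $C$. Let $M=\sum n_C\,C$, with degrees $a_M$ and $b_M$. Then
\begin{equation*}
 \sigma\,(\lambda a_M+\lambda^{-1}b_M)=\sigma\,D\cdot M=(v,u-v)\leq\|v\|-\|v\|^2\leq\tfrac14 .
\end{equation*}
So $b_M\leq\lambda/(4\sigma)$ and $a_M\leq\lambda^{-1}/(4\sigma)$. Finally
\begin{equation*}
 sD+P_u=\bigl(\sigma D+P_v\bigr)+\bigl((s-\sigma)D-b_MF-a_MF'\bigr)+M .
\end{equation*}
The first bracket is nef. The second is ample, since $s>\sigma+1/(4\sigma)$.
\end{proof}

\subsection{Relation to other work}

Lemma~\ref{adj_lem} is classical. Playing the Eichler--Shimura relation against the gonality is the method of Kenku and Momose~\cite{km} for automorphisms of $X_0(N)$, which Dose, Lido and Mercuri~\cite{dlm} applied to Cartan curves. Lemma~\ref{commute_lem} uses it for correspondences of degree proportional to the genus. Hwang and To~\cite{ht} and Bakker and Tsimerman~\cite{bt} control intersections with the diagonal and with Hecke correspondences by hyperbolic volume estimates instead. Theorem~\ref{cone_thm} applies to every $u$ over $k$, including the projector onto an arbitrary factor of the Jacobian.

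\section{The height inequality}\label{height_sec}

\subsection{Definitions and statement}

\begin{thm}\label{main_thm}
There is an effectively computable constant $c$, depending only on $X$ and $X'$, with the following property. If $x\in X(\bar\QQ)$ and $y\in X'(\bar\QQ)$ are not isogenous and $|x|,|y|\geq c$, then
\begin{equation*}
 \bigl|\langle ux,y\rangle\bigr|\leq\frac{10\,\|u\|}{\sqrt{gg'}}\;|x|\,|y|
 \qquad\text{for all }u\in\Hom_k(J,J')\otimes\RR .
\end{equation*}
\end{thm}

The case $u=1$ and $x=y$ shows that some isogenous pairs must be excluded.

Until Section~\ref{end_subsec}, we fix a non-zero $u\in\Hom_k(J,J')\otimes\QQ$, and constants may depend on $X$, $X'$ and $u$. We abbreviate $m(x,y)=|x|\,|y|/\sqrt{gg'}$. For rational $\alpha$ and $\beta$, the quadratic form
\begin{equation*}
 q_{\alpha,\beta}(x,y)=\frac{\alpha}{2g}\,|x|^2+\frac{\beta}{2g'}\,|y|^2-\langle ux,y\rangle
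\end{equation*}
is the canonical height of a symmetric $\QQ$-line bundle on $J\times J'$. We give this bundle its canonical adelic metric and pull it back to $X\times X'$, working over $\QQ(\zeta_N)$. The result has the form
\begin{equation*}
 \bar L_{\alpha,\beta}=\alpha\bar F+\beta\bar F'+\bar P ,
\end{equation*}
where $\bar F$ comes from $X$, $\bar F'$ comes from $X'$, and the three classes are $F$, $F'$ and $P_u$. See~\cite[Chapter~9]{bg} for the facts on canonical heights used here.

\subsection{Points of comparable height}

\begin{lem}\label{near_lem}
For every $R\geq1$ there is an effective $c_1$ such that $\langle ux,y\rangle\leq9.6\,\|u\|\,m(x,y)$ whenever $x$ and $y$ are not isogenous, $|x|,|y|\geq c_1$ and $R^{-1}\leq|y|/|x|\leq R$.
\end{lem}

\begin{proof}
Since $\sqrt{90}<9.5$, there is a finite set of positive rational pairs $(\alpha,\beta)$ with $\alpha\beta=90\|u\|^2$ such that, for any ratio $|y|/|x|$ in the given range, one of them satisfies
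\begin{equation*}
 \frac{\alpha}{2g}\,|x|^2+\frac{\beta}{2g'}\,|y|^2\leq9.5\,\|u\|\,m(x,y).
\end{equation*}
For each pair, Theorem~\ref{cone_thm} and the openness of the ample cone give an effective $\QQ$-divisor $M$, supported on modular correspondences, such that $L_{\alpha,\beta}-M$ is ample. Hence $q_{\alpha,\beta}$ is bounded below outside the support of $M$, and in particular on non-isogenous pairs. The bound is effective, since $M$ and a very ample multiple of $L_{\alpha,\beta}-M$ can be found by a terminating search. The lemma follows.
\end{proof}

\subsection{Points of very different height}

The next lemma holds for any two curves of genus at least two. It is Vojta's inequality~\cite{vojta2} with the diagonal replaced by $u$; compare the general inequalities of R\'emond~\cite{remond}. We include a proof because we need the constant. It follows Yuan's version~\cite{yuan2} of Vojta's argument and uses two known theorems.
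\begin{itemize}
 \item \emph{The arithmetic Siu inequality} (\cite[Theorem~2.2]{yuan1} and~\cite[Theorem~5.2.2]{yz}). Let $\bar A$ and $\bar B$ be nef adelic line bundles on a projective surface over a number field. If $\bar A^3>3\bar A^2\bar B$, then some positive multiple of $\bar A-\bar B$ has a non-zero section of norm at most $1$ at all places.
 \item \emph{Dyson's lemma} (\cite[Theorem~0.4]{vojta1}). Let $Z$ be an effective divisor on $X\times X'$ with $d_1=Z\cdot F'\geq d_2=Z\cdot F>0$. Its index $t$ at a point is the least value of $i/d_1+j/d_2$ among the monomials $z^iw^j$ of a local equation. Then
 \begin{equation*}
  \tfrac12\min\{t,1\}^2\leq\frac{Z^2}{2d_1d_2}+O\Bigl(\frac{d_2}{d_1}\Bigr),
 \end{equation*}
 with an explicit constant depending only on the genera.
\end{itemize}

\begin{lem}\label{far_lem}
There are effective $R$ and $c_2$ such that $\langle ux,y\rangle\leq\|u\|\,m(x,y)$ whenever $|x|\geq c_2$ and $|y|\geq R\,|x|$.
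\end{lem}

\begin{proof}
Let $\eta>0$ be small and rational; implied constants will not depend on it. Take positive rational $\alpha$ and $\beta$ with $2\alpha\beta=(1+\eta)\|u\|^2$ and $\beta\leq\eta\alpha$. Write $\bar L=\bar L_{\alpha,\beta}$, so that $L^2=\eta\|u\|^2$.

We first construct a small section. Put $\bar B=2gg'\alpha\bar F$ and $\bar A=\bar L+\bar B$. The bundle on $J\times J'$ from which $A$ comes is ample, because $(1+2gg')\alpha\beta>gg'\|u\|^2$. So $\bar A$ and $\bar B$ are nef. The projection formula gives $\bar F^3=0$ and $\bar F^2\bar P=0$, the latter because $P$ has degree zero on the fibres. As $\alpha\beta$ is bounded, expanding the product shows that $\bar A^2\bar B=O(\alpha)$. Multiplying the archimedean norms of $\bar A$ by $e^{-\kappa}$ with $\kappa\geq0$ keeps it nef, and it increases $\bar A^3-3\bar A^2\bar B$ by
\begin{equation*}
 3\kappa\,(A^2-2A\cdot B)=3\kappa\,L^2=3\kappa\eta\,\|u\|^2 ,
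\end{equation*}
as $B^2=0$. Since $\bar A^3\geq0$, the Siu inequality applies for some $\kappa=O(\alpha/\eta)$. We obtain $n\geq1$ and a non-zero section $\phi$ of $nL$ whose norm is at most $1$ at the finite places and at most $e^{n\kappa}$ at the infinite places.

By Dyson's lemma, with $d_1=n\alpha$ and $d_2=n\beta$, the index of $\phi$ at $(x,y)$ is $O(\sqrt\eta)$. Choose $(i,j)$ attaining it, so that $i\ll n\alpha\sqrt\eta$ and $j\ll n\beta\sqrt\eta$. The corresponding Taylor coefficient is a non-zero element of the fibre of $nL+i\,\omega_X+j\,\omega_{X'}$ at $(x,y)$. We estimate its norms over a number field over which $x$ and $y$ are rational and both curves are semistable. We metrise $\omega_X$ and $\omega_{X'}$ by the dualising sheaves of the minimal regular models and by fixed metrics at infinity. This is compatible with extensions of the field and defines Weil heights $h_\omega$ and $h_{\omega'}$.

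At a finite place, $x$ and $y$ reduce to smooth points. The product of their residue discs maps into a translate of the kernel of reduction of $J\times J'$. There a canonically metrised bundle has a trivialisation of constant norm. A power series bounded by $1$ on the open unit polydisc has coefficients bounded by $1$, so our element has norm at most $1$. At an infinite place, we use a fixed finite cover by coordinate polydiscs and fixed trivialisations of $F$, $F'$ and $P$. Cauchy's inequality then bounds the norm by $e^{n\kappa+O(n\alpha)}$. The product formula gives
\begin{equation*}
 n\,q_{\alpha,\beta}(x,y)+i\,h_\omega(x)+j\,h_{\omega'}(y)\geq-O(n\alpha/\eta).
\end{equation*}
For $|x|,|y|\geq1$ we have $h_\omega(x)\ll|x|^2$ and $h_{\omega'}(y)\ll|y|^2$. Hence
\begin{equation*}
 \langle ux,y\rangle\leq\bigl(1+O(\sqrt\eta)\bigr)\Bigl(\frac{\alpha}{2g}\,|x|^2+\frac{\beta}{2g'}\,|y|^2\Bigr)+O(\alpha/\eta).
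\end{equation*}
By continuity this holds for real $\alpha$ and $\beta$ too. Choose them so that $\alpha|x|^2/g=\beta|y|^2/g'$. The condition $\beta\leq\eta\alpha$ holds if $R^2\geq g'/(g\eta)$, and we find
\begin{equation*}
 \langle ux,y\rangle\leq\Bigl(1+O(\sqrt\eta)+O\bigl(\eta^{-1}|x|^{-2}\bigr)\Bigr)\,\frac{\|u\|}{\sqrt2}\;m(x,y).
\end{equation*}
It remains to take $\eta$ small and then $c_2$ large.
\end{proof}

\subsection{End of proof of Theorem~\ref{main_thm}}\label{end_subsec}

Apply Lemma~\ref{far_lem} to $u$, and also to $u^\dagger$ with the two curves exchanged. Then apply Lemma~\ref{near_lem} with the larger of the two values of $R$. This shows that $\langle ux,y\rangle\leq9.6\,\|u\|\,m(x,y)$ for all non-isogenous $x$ and $y$ whose heights exceed an effective constant depending on $u$. Now choose finitely many rational $u$ of norm at most $1$ whose convex hull contains the ball of radius $0.96$ in $\Hom_k(J,J')\otimes\RR$. As $\langle ux,y\rangle$ is linear in $u$, the theorem follows. \hfill\qedsymbol

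\section{Points of low degree}\label{degree_sec}

\subsection{Definitions and statement}

Suppose that $X_{\cH}$ has $\nu$ geometric components, of genus $g\geq2$. They are permuted transitively by Galois, and $\nu\leq2$ if the level is prime. By the height of a point we now mean the absolute logarithmic height of its $j$-invariant. It is effectively comparable with $|x|^2$.

\begin{defi}
Decompose $J_{\cH}$ up to isogeny into simple factors over $\QQ$. For an integer $r\geq0$, let $a_r(\cH)$ be the sum of the dimensions of those factors $B$, counted with multiplicity, for which $\End_{\QQ}(B)\otimes\QQ$ is a totally real field of degree $\dim B$ and the rank of $B(\QQ)$ is at most $r\dim B$.
\end{defi}

\begin{thm}\label{degree_thm}
There is an effectively computable constant $c(\cH)$ with the following property. Let $r\geq0$ and $d\geq1$ satisfy
\begin{equation*}
 a_r(\cH)>200\,\nu\,(r+1)^2d^2 .
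\end{equation*}
Take any $r+1$ distinct non-cuspidal closed points of $X_{\cH}$, of degree at most $d$ and of height greater than $c(\cH)$. Then two distinct geometric points above them are isogenous.
\end{thm}

For $r=0$, this bounds the height of all points of degree at most $d$ whose conjugates are pairwise non-isogenous.

\subsection{Angles in the eigenspaces}

Write $a=a_r(\cH)$. By Poincar\'e's reducibility theorem, we may realise the simple factors as mutually orthogonal abelian subvarieties of $J_{\cH}$. The Rosati involution is trivial on a totally real field. Hence the real embeddings of the fields $\End_\QQ(B)\otimes\QQ$ give self-adjoint idempotents $e_1,\dots,e_a$ in $\End_{\QQ}(J_{\cH})\otimes\RR$ with $e_ie_j=0$ for $i\neq j$. Each has trace $2$ on $H_1$, and each space $e_i\bigl(J_{\cH}(\QQ)\otimes\RR\bigr)$ has dimension at most $r$.

For a point with $|x|\neq0$, put $\hat x=\sqrt{\nu g}\;x/|x|$. For two such points, let $w(x,y)$ be the vector $\bigl(\langle e_i\hat x,\hat y\rangle\bigr)_{i}$ in the Euclidean space $\RR^a$.

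\begin{prop}\label{angle_prop}
Let $x$ and $y$ be non-isogenous points of $X_{\cH}(\bar\QQ)$ whose heights exceed an effective constant depending only on $\cH$. Then
\begin{equation*}
 \bigl\|w(x,y)\bigr\|^2\leq200\,\nu\qquad\text{and}\qquad\bigl\|w(x,x)-(1,\dots,1)\bigr\|\leq1 .
\end{equation*}
\end{prop}

\begin{proof}
Over $k$, the Jacobian $J_{\cH}$ is the product of the Jacobians of the $\nu$ components. An endomorphism over $\QQ$ is thus a matrix of homomorphisms over $k$. Its diagonal entries are Galois conjugate, so each carries the fraction $1/\nu$ of the trace.

Let $t\in\RR^a$ and $u=\sum t_ie_i$. The squared norms of the entries in one column of $u$ add up to the trace of a diagonal entry of $u^\dagger u=\sum t_i^2e_i$, which is $2\|t\|^2/\nu$. Apply Theorem~\ref{main_thm} to the entry going from the component of $x$ to that of $y$. We get $|\langle u\hat x,\hat y\rangle|\leq10\sqrt{2\nu}\,\|t\|$ for all $t$, which is the first claim.

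On the component of $x$, the function $\langle e_ix,x\rangle$ is a height for a real divisor class of degree $2/\nu$, while $|x|^2$ is a height for a class of degree $2g$. So N\'eron's estimate for classes of degree zero gives $\langle e_ix,x\rangle=|x|^2/(\nu g)+O(1+|x|)$. The constant is effective, and it is independent of the choice of $e_i$ because $\|e_i\|^2=2$. This proves the second claim.
\end{proof}

\subsection{End of proof of Theorem~\ref{degree_thm}}

Let the closed points have degrees $d_0,\dots,d_r$, and suppose that the geometric points above them are pairwise non-isogenous. Put $z_s=d_s^{-1/2}\sum\hat x$, where $x$ runs over the conjugates lying above the $s$-th point. Conjugate points have the same norm, so $z_s$ belongs to $J_{\cH}(\QQ)\otimes\RR$.

For each $i$, the $r+1$ vectors $e_iz_s$ lie in a space of dimension at most $r$. Their Gram matrix $G_i$ is therefore singular. So $G_i-1$ has the eigenvalue $-1$, and the squares of its entries add up to at least $1$.

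Now fix $s$ and $t$, and view the $(s,t)$-entries of $G_1-1,\dots,G_a-1$ as a vector in $\RR^a$. If $s\neq t$, it is $(d_sd_t)^{-1/2}$ times a sum of $d_sd_t$ vectors $w(x,y)$. By Proposition~\ref{angle_prop}, its norm is at most $d\sqrt{200\nu}$. If $s=t$, the same proposition bounds its norm by $(d-1)\sqrt{200\nu}+1\leq d\sqrt{200\nu}$. Summing the squares of all entries in these two ways gives $a\leq200\,\nu\,(r+1)^2d^2$, contrary to the hypothesis. \hfill\qedsymbol

\subsection{Relation to earlier height bounds}

Comparing a Gram matrix of heights with a Mordell--Weil rank goes back to Dem'janenko and Manin~\cite{manin}. They need several independent maps from the curve to one abelian variety, whereas we use several points and a single map. Mumford's inequality~\cite{mumford} bounds $\langle x,y\rangle$ from above only, which cannot prevent a sum of conjugates from vanishing. Vojta's inequality says nothing about conjugate points, since they have equal height. The closest precedent for Theorem~\ref{degree_thm} is Parent's bound~\cite{parent} for the quadratic points on $X_0(p)$ which do not come from $X_0^+(p)(\QQ)$. His bound is polynomial in $p$, but it assumes a conjecture of Brumer on the dimension of the winding quotient.

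\section{Examples}\label{examples_sec}

We now take $N=p$ prime. Call an elliptic curve $E$ over $\bar\QQ$ \emph{solitary} if distinct conjugates of $j(E)$ belong to non-isogenous curves. We view $E$ as a curve over $\QQ(j(E))$ and call the degree of this field the degree of $E$.

\subsection{Newforms of level $p^2$}

We need many factors of small rank. The following lemma is a standard application of Duke's method~\cite{duke}; see also Dogra and Le Fourn~\cite{dlf}.

\begin{lem}\label{forms_lem}
Let $\varepsilon>0$ and $r\in\{0,1\}$. If $p$ is large enough, then at least $p^{2-\varepsilon}$ newforms $f$ in $S_2(\Gamma_0(p^2))$ have an $L$-function vanishing to order exactly $r$ at $s=1$.
\end{lem}

\begin{proof}
Give $S_2(\Gamma_0(p^2))$ the Petersson norm $\int|f|^2\,dx\,dy$ and give its dual the dual norm. Let $a_n$ be the functional given by the $n$-th Fourier coefficient and put
\begin{equation*}
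 \ell(f)=\int_0^\infty f(iy)\,(\log py)^r\,dy .
\end{equation*}
For a newform, $p\,\ell(f)$ is the $r$-th derivative at $1$ of the completed $L$-function. By the functional equation, $\ell(f)\neq0$ implies that the order of vanishing is $r$.

Let $\delta>0$ be small. By the Fricke involution, the part $y<p^{-2-\delta}$ of the integral is negligible. Up to a functional of norm $O(p^{-10})$, we thus have $\ell=\sum c_na_n$, summed over $n\leq p^{2+2\delta}$, with $c_1\gg1$ and $c_n\ll(\log p)/n$. The Petersson formula and Weil's bound show that the inner product of $a_n$ with $a_1$ is $O(n\,p^{-3+\delta})$, plus $4\pi$ if $n=1$. Hence the inner product of $\ell$ with $a_1$ is $\gg1$. The large sieve~\cite[Theorem~2]{di} states that
\begin{equation*}
 \Bigl\|\sum_{n\leq M}c_na_n\Bigr\|^2\ll\bigl(1+M^{1+\delta}p^{-2}\bigr)\sum_{n\leq M}n\,|c_n|^2 ,
\end{equation*}
so $\|\ell\|\ll p^{O(\delta)}$.

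For a newform $f$ of level $p$, the forms $f(z)$ and $p\,f(pz)$ both have $p$ times the squared norm of $f$ at level $p$, and their angle has cosine $\pm1/p$. By the Petersson formula at level $p$, the restriction of $a_1$ to the old space therefore has squared norm $O(1/p)$. Its contribution to the inner product above is negligible. The Cauchy--Schwarz inequality now gives $\sum\|f\|^{-2}\gg p^{-O(\delta)}$, the sum running over the normalised newforms with $\ell(f)\neq0$. Each of them has $\|f\|^2\gg p^{2-\delta}$ by Hoffstein and Lockhart~\cite{hl}.
\end{proof}

For such a form, the abelian variety $A_f$ has rank $r\dim A_f$ over $\QQ$, by the theorems of Gross--Zagier~\cite{gz} and Kolyvagin--Logachev~\cite{kl}. Its endomorphism algebra over $\QQ$ is its Hecke field $K_f$, which is totally real of degree $\dim A_f$.

\subsection{Necklaces}

\begin{thm}\label{necklace_thm}
Let $\varepsilon>0$ and let $p$ be large in terms of $\varepsilon$. There is an effectively computable $c(p)$ such that the following holds for the solitary elliptic curves of degree at most $p^{1-\varepsilon}$ and height greater than $c(p)$.
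\begin{enumerate}
 \item None of them has its mod $p$ Galois image in a non-split Cartan subgroup.
 \item If two of them have their images in normalisers of non-split Cartan subgroups, then one is isogenous to a conjugate of the other.
\end{enumerate}
\end{thm}

\begin{proof}
Such a curve $E$ gives a closed point on $\Xn(p)$ or on $\Xn^+(p)$ with residue field $\QQ(j(E))$, and the conjugates of this point are pairwise non-isogenous. Both modular curves have $\nu=1$. By Chen~\cite{chen} and de Smit--Edixhoven~\cite{dse}, their Jacobians are isogenous over $\QQ$ to the new parts of $J_0(p^2)$ and $J_0^+(p^2)$. The latter contains all newforms of sign $-1$. Lemma~\ref{forms_lem} therefore gives $a_0\geq p^{2-\varepsilon}$ for $\Xn(p)$ and $a_1\geq p^{2-\varepsilon}$ for $\Xn^+(p)$. For large $p$, this exceeds $800\,p^{2-2\varepsilon}$. Apply Theorem~\ref{degree_thm} with $r=0$ and with $r=1$.
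\end{proof}

\subsection{Exceptional subgroups}

Serre's study of inertia at $p$ excludes the projective images $A_4$, $S_4$ and $A_5$ in degrees below a constant times $p$. The following height bound holds well beyond that range.

\begin{thm}
Let $\varepsilon>0$ and let $p$ be large in terms of $\varepsilon$. The solitary elliptic curves of degree at most $p^{3/2-\varepsilon}$ whose projective mod $p$ image has order at most $60$ have height bounded by an effectively computable function of $p$.
\end{thm}

\begin{proof}
Let $\mathcal A$ be the group of scalars, and let $\cH\supset\mathcal A$ be a subgroup with $[\cH:\mathcal A]\leq60$. The group $\PGL_2(\Fp)$ acts on $X_{\mathcal A}$ over $\QQ$. For a newform $f$ in $S_2(\Gamma_0(p^2))$, consider the representation
\begin{equation*}
 V=\bigl(\Hom_{\QQ}(A_f,J_{\mathcal A})\otimes\QQ\bigr)\otimes_{K_f}\CC .
\end{equation*}
It is non-zero, because $A_f$ occurs in the Jacobian of $\Xn(p)$. It has no invariants under $\PSL_2(\Fp)$, because $X(1)$ has genus zero. So it has an irreducible constituent of dimension at least $p-1$. The character of this constituent has absolute value at most $2$ away from the identity. Hence the multiplicity of $A_f$ in $J_{\cH}$, which is $\dim V^{\cH}$, is at least $(p-119)/60$.

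By Lemma~\ref{forms_lem}, we get $a_0(\cH)\gg p^{3-\varepsilon}$. For large $p$, this exceeds $400\,p^{3-2\varepsilon}$. As $\nu\leq2$, we conclude by applying Theorem~\ref{degree_thm} with $r=0$ to each of the finitely many groups $\cH$.
\end{proof}

\end{document}
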